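\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathsf P}
\newcommand{\EE}{\mathsf E}
\newcommand{\Var}{\mathsf V}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\1}{\mathbf 1}
\newcommand{\Fcal}{\mathcal F}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Identification of the sine process through a single second-order statistic}
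\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the sine process is the unique most repulsive stationary strongly Rayleigh point process on the line, and that one number identifies it. The number is the average of the pair correlation against a Cauchy kernel of any fixed width. It always lies between its values for the sine and the Poisson processes, and each extreme value determines the whole law. No kernel, Hamiltonian or matrix model is assumed. The sine process is also the only member of the class whose spectral density stays on or below the ramp $|\xi|$ near the origin, and the Dyson--Mehta growth $\pi^{-2}\log L$ is a lower bound for the number variance of every member. The proofs rest on a sharp inequality for finite strongly Rayleigh measures with a fixed number of points: the product of phases attached to the points has no more variance than their sum. Equality forces the determinantal formula for ratios of characteristic polynomials. As an application, under the Riemann Hypothesis, the GUE hypothesis for the zeros of the zeta function is equivalent to the strong Rayleigh property of their limit processes.
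\end{abstract}

\section{Introduction}

Let $S$ be a stationary point process with intensity $\lambda$ and pair correlation $g$. In general $g$ says little about the law of $S$. Negative dependence changes this: \citet{FFGM} show that a negatively associated process with $g=1$ is Poisson, and that one projection onto a line is enough to decide whether $g=1$. Thus second-order information identifies the least repulsive process in the class. We ask about the other end: \emph{is there a most repulsive negatively dependent process, and does second-order information identify it too?}

We answer both questions affirmatively for strongly Rayleigh processes on the line. The strong Rayleigh property is the notion of negative dependence introduced by \citet{BBL}. The class contains the Poisson processes and the determinantal processes with Hermitian kernel. Unlike the determinantal class, it is closed under independent superposition and displacement, and under the projections of \citet{FFGM}.

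The extremal process is the \emph{sine process}, the determinantal process with kernel $\sin(\pi\lambda(x-x'))/\pi(x-x')$, which describes the bulk eigenvalues of the Gaussian unitary ensemble (GUE). We prove in Theorem~\ref{thm:main} that, for every $a>0$,
\begin{equation}\label{eq:intro}
0\;\le\;\lambda\int_\R\frac{a^2}{a^2+x^2}\,\big(1-g(x)\big)\,dx\;\le\;1-\frac{1-e^{-2\pi\lambda a}}{2\pi\lambda a}.
\end{equation}
Equality on the left, for one $a$, characterizes the Poisson process. Equality on the right, for one $a$, characterizes the sine process. The sine process is also identified by its spectral density on an arbitrarily small neighbourhood of the origin.

The two ends of \eqref{eq:intro} are of a different nature. On the left, covariances of one sign add up to zero, so they all vanish. On the right, a single number has to produce nontrivial correlations of every order. The mechanism is as follows. We reveal a discretization of $S$ site by site, and follow the conditional expectation of the ratio $R(s,t)=\prod_{x\in S}(s-x)/(t-x)$. Each increment of this martingale, divided by $s-t$, either vanishes identically or has no zeros for $s,t$ in the upper half-plane. This gives the upper bound. Its equality case follows from the chain
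\begin{align*}
\text{equality for one }a
&\ \Longrightarrow\ \text{the increments factorize in $s$ and $t$}\\
&\ \Longrightarrow\ \det\Big[\frac{R(s_k,t_l)}{s_k-t_l}\Big]\text{ commutes with the expectation}\\
&\ \Longrightarrow\ S\text{ is the sine process}.
\end{align*}
The second step holds because the determinant is affine along directions of rank one. The third holds because stationarity determines $\EE R(s,t)$.

Extremal properties of the sine process were known among determinantal processes with a translation-invariant kernel. There it has the slowest growth of the number variance \citep{Soshnikov}, the least renormalized energy \citep{BorodinSerfaty} and the strongest local repulsion \citep{BiscioLavancier}. These results optimize over the Fourier transform of the kernel, which a strongly Rayleigh process need not have. Other characterizations start from the logarithmic interaction, through the free energy \citep{EHL}, the DLR equations \citep{Assiotis} or the full hierarchy of loop equations \citep{BourgadeHuang}. Ours assumes no interaction, and no equation beyond second order.

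The determinantal formula in the chain is due to \citet{FyodorovStrahov} for unitary ensembles; see \citet{BOS} and \citet{BufetovLazag} for extensions. We derive it from negative dependence. The revealing martingale was used for strongly Rayleigh measures by \citet{PemantlePeres}, the Schwarz lemma was used to bound their correlations by \citet{AASV}, and the behaviour of determinants under random rank-one updates is central to \citet{MSS}.

Identification from low frequencies matters in number theory. Under the Riemann Hypothesis, \citet{Montgomery} proved that the zeros of the zeta function have the spectral density of the sine process for $|\xi|<1$. This does not determine their law, even together with all the known band-limited higher correlations \citep{LagariasRodgers}. Together with the strong Rayleigh property, it does (Corollary~\ref{cor:zeta}). We do not prove that the zeros have this property.

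Sections~\ref{sec:sr} and~\ref{sec:ratios} introduce the processes and the ratios. Sections~\ref{sec:palm} and~\ref{sec:finite} prove the finite inequality, and Section~\ref{sec:main} contains the main theorem. A test and the application close the paper. The proofs of Lemma~\ref{lem:approx}, Proposition~\ref{prop:poisson} and Lemma~\ref{lem:mean} are in Appendix~\ref{app:proofs}.

\section{Strongly Rayleigh processes}\label{sec:sr}

Write $\HH$ for the open upper half-plane, $S(\varphi)=\sum_{x\in S}\varphi(x)$, and $\widehat\varphi(\xi)=\int\varphi(x)e^{-2\pi i\xi x}dx$. Points are counted with multiplicity. The variance of a complex variable is $\Var Z=\EE|Z-\EE Z|^2$. A polynomial is \emph{stable} if it does not vanish when all its variables lie in $\HH$. The generating polynomial of a bounded vector $Z$ of nonnegative integer variables is $\EE\prod_kz_k^{Z_k}$.

\begin{definition}[Strongly Rayleigh process]
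A point process on $\R^d$ is \emph{strongly Rayleigh} if, for every finite family of disjoint bounded boxes, the vector of counts is a limit in law of bounded vectors with stable generating polynomials.
\end{definition}

These count vectors are the t-stable vectors of \citet{LVR}. They are negatively associated, and their class is closed under weak limits \citep[\S3]{LVR}.

Determinantal processes with a Hermitian kernel $K$ are strongly Rayleigh. Indeed, the counts in $B_1,\dots,B_n$ have generating function $\det(I+\sum_k(z_k-1)A_k)$, where the operators $A_k=K^{1/2}\1_{B_k}K^{1/2}$ are positive and of trace class, and $\sum_kA_k\le I$. Compressing them to finite-dimensional subspaces gives stable generating polynomials \citep[Proposition~2.4]{BBL}. Further examples come from independent superposition, which multiplies generating functions, and from independent thinning, displacement and projection, which replace each variable by a convex combination of variables and~$1$.

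\begin{definition}[Finite model]
A \emph{finite model} consists of sites $x_1,\dots,x_N\in\R\cup\{\infty\}$, not necessarily distinct, and a random vector $X\in\{0,1\}^N$ with deterministic sum and stable generating polynomial. Its point process is $\{x_k:X_k=1,\ x_k\ne\infty\}$.
\end{definition}

Conditioning on the value of a coordinate amounts to sending a variable to $0$ or to infinity. By Hurwitz's theorem, it turns a finite model into a finite model.

\begin{lemma}[Approximation]\label{lem:approx}
Let $S$ be strongly Rayleigh on $\R$ and let $I$ be a compact interval. There are finite models with sites in $I\cup\{\infty\}$ whose point processes $S_n$ satisfy $\EE F(S_n)\to\EE F(S\cap I)$ for every weakly continuous function $F$ of finite configurations in $I$ that grows at most exponentially with the number of points.
\end{lemma}

In particular, counts have all moments. From now on, stationary processes are assumed to have positive intensity.

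\begin{proposition}[Comparison with the Poisson process]\label{prop:poisson}
Let $S$ be a stationary strongly Rayleigh process on $\R$ with intensity $\lambda$. If $v\ge-1$ is continuous on a compact interval and vanishes outside it, then
\begin{equation}\label{eq:subpoisson}
\EE\prod_{x\in S}(1+v(x))\le\exp\Big(\lambda\int v\Big),
\qquad
\Var S(v)\le\lambda\int v^2 .
\end{equation}
The process is simple and has a second-order product density $\lambda^2g(x-x')$, with $0\le g\le1$ and $\lambda\int(1-g)\le1$. If $g=1$ almost everywhere, then $S$ is Poisson.
\end{proposition}

The last assertion is a case of the criterion of \citet{FFGM}. The \emph{spectral density} of $S$ is the even continuous function $\sigma=\lambda-\lambda^2\,\widehat{1-g}$. It satisfies
\begin{equation}\label{eq:spectral}
\Var S(\varphi)=\int_\R|\widehat\varphi(\xi)|^2\sigma(\xi)\,d\xi,\qquad\varphi\in L^1\cap L^2,
\end{equation}
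and $0\le\sigma\le\lambda$ by \eqref{eq:subpoisson}. For the sine process, $\sigma(\xi)=\min(|\xi|,\lambda)$. We denote the middle and the right-hand terms of \eqref{eq:intro} by
\[
J_a(S)=\lambda\int_\R\frac{a^2}{a^2+x^2}\big(1-g(x)\big)\,dx,
\qquad
J_a^*=1-\frac{1-e^{-2\pi\lambda a}}{2\pi\lambda a}.
\]

\section{Ratios of characteristic polynomials}\label{sec:ratios}

For a finite configuration, $s\in\C$ and $t\in\C\setminus\R$, put
\[
R(s,t)=\prod_{x}\frac{s-x}{t-x},\qquad
Y(s,t)=\frac{R(s,t)-1}{s-t},\qquad
m(t)=Y(t,t)=\sum_x\frac1{t-x}.
\]
A site at $\infty$ contributes the factor $1$ and the summand $0$. The function $Y$ is a polynomial in $s$, is holomorphic in $t$, and satisfies $Y(\bar s,\bar t)=\overline{Y(s,t)}$.

\begin{lemma}[Stationarity determines the mean ratio]\label{lem:mean}
Let $S$ be a stationary strongly Rayleigh process with intensity $\lambda$. As $L\to\infty$, the functions $R$, $Y$ and $m$ of $S\cap[-L,L]$ converge in $L^p$ for every $p<\infty$, locally uniformly in $(s,t)$. We keep the same names for the limits. Their $L^p$ norms are bounded in terms of $\lambda,p,s,t$ only, and
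\begin{equation}\label{eq:mean}
\EE R(s,t)=e_\lambda(s,t):=\exp\big(-i\pi\lambda\operatorname{sgn}(\Im t)\,(s-t)\big).
\end{equation}
\end{lemma}

The reason for \eqref{eq:mean} is that a holomorphic function invariant under real translations is constant. A similar argument appears in \citet{AizenmanWarzel}.

\begin{definition}[Deficit]
For $y>0$, the \emph{deficit} of a finite model, or of a process as in Lemma~\ref{lem:mean}, is
\begin{equation}\label{eq:deficit}
\Psi(y)=4y^2\big(\Var\,Y(iy,iy)-\Var\,Y(-iy,iy)\big)
=4y^2\,\Var\,m(iy)-1+|\EE R(-iy,iy)|^2 .
\end{equation}
\end{definition}

The second equality uses $|R(-iy,iy)|=1$. Under stationarity the deficit is a second-order quantity.

\begin{lemma}[The deficit of a stationary process]\label{lem:deficit}
Let $S$ be as in Lemma~\ref{lem:mean}, and let $a=2y$. Then
\begin{equation}\label{eq:deficit2}
\Psi(y)=(2\pi a)^2\int_0^\infty\big(\sigma(\xi)-\min(\xi,\lambda)\big)e^{-2\pi a\xi}\,d\xi
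=2\pi\lambda a\,\big(J_a^*-J_a(S)\big).
\end{equation}
In particular, the sine process has $\Psi=0$ and $J_a=J_a^*$.
\end{lemma}

\begin{proof}
The Fourier transform of $1/(iy-x)$ has squared modulus $4\pi^2e^{-2\pi a|\xi|}$ on one half-line and vanishes on the other. Applying \eqref{eq:spectral} to its truncations gives
\[
a^2\,\Var\,m(iy)=(2\pi a)^2\int_0^\infty\sigma(\xi)e^{-2\pi a\xi}\,d\xi=2\pi\lambda a\,\big(1-J_a(S)\big).
\]
The last step is Parseval's formula, since $a^2/(a^2+x^2)$ has transform $\pi ae^{-2\pi a|\xi|}$. By \eqref{eq:mean},
\[
1-|\EE R(-iy,iy)|^2=1-e^{-2\pi\lambda a}=(2\pi a)^2\int_0^\infty\min(\xi,\lambda)e^{-2\pi a\xi}\,d\xi .
\]
Subtract the second identity from the first.
\end{proof}

\section{Palm increments and the Schwarz lemma}\label{sec:palm}

In this section we fix a finite model and an index $j$ with $p_j=\PP(X_j=1)\in(0,1)$. The effect of a point at site $j$ is measured by the \emph{Palm increment}
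\[
Q(s,t)=\EE\big(Y(s,t)\mid X_j=1\big)-\EE\big(Y(s,t)\mid X_j=0\big).
\]
It is a polynomial in $s$, and $Q(\bar s,\bar t)=\overline{Q(s,t)}$.

We use two forms of the Schwarz--Pick lemma. Let $h$ be holomorphic on $\HH$, and let $z,z'$ be at distance $d$ for the hyperbolic metric $|dz|/\Im z$. Then
\begin{align}
\Re h\ge0&\quad\Longrightarrow\quad|h(z')|\le e^d\,|h(z)|,\label{eq:H1}\\
|h|\le1&\quad\Longrightarrow\quad1-|h(z')|^2\le e^d\,\big(1-|h(z)|^2\big).\label{eq:H2}
\end{align}
These follow by integrating $|h'|\le\Re h/\Im z$ and $|h'|\le(1-|h|^2)/(2\Im z)$ along a geodesic. The distance from $i$ to $iy$ is $|\log y|$. The distance from $i$ to $z$ is at most $-\log(1-|z-i|)$ when $|z-i|<1$. Put
\[
U=\{z:|z-i|\le1/4\},\qquad U^\pm=\{z:z\in U\text{ or }\bar z\in U\}.
\]

\begin{lemma}[Palm increments have no zeros]\label{lem:stable}
Either $Q$ vanishes identically or it has no zeros in $\HH^2$. Moreover,
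\begin{align}
|Q(iy,iy)|&\ge y^{-3}\,|Q(i,i)|,&&y\ge1,\label{eq:Qlower}\\
|Q(s,t)|&\le10\,|\EE R(s,t)|\,|Q(i,i)|,&&s,t\in U.\label{eq:Qupper}
\end{align}
\end{lemma}

\begin{proof}
Write the generating polynomial of $X$ as $p_jz_jA+(1-p_j)B$. Here $A$ and $B$ are the generating polynomials of the other coordinates given $X_j=1$ and $X_j=0$. They are stable and homogeneous, with $\deg B=\deg A+1$. Let $\rho=B/A$.

On $\HH^{N-1}$ we have $\Im\rho\ge0$, since otherwise $z_j=-(1-p_j)\rho/p_j$ would lie in $\HH$ and give a zero. Also $\rho(c\1)=c$, so $\rho$ is not constant and maps $\HH^{N-1}$ into $\HH$. A closed Euclidean disc $D\subset\HH$ is a hyperbolic disc, say with centre $c$. Map $\HH$ onto the unit disc so that $c$ goes to $0$. The Schwarz lemma on the polydisc then gives
\begin{equation}\label{eq:disc}
\rho(D^{N-1})\subset D .
\end{equation}
By homogeneity we may rotate $D$ about the origin. Hence, for every closed disc $D$ not containing $0$, the polynomial $A$ has no zeros on $D^{N-1}$ and \eqref{eq:disc} holds.

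Let $\HH_-$ be the closed lower half-plane together with $\infty$. For distinct $s,t\in\HH$, the set
\[
D_{s,t}=\Big\{\frac{s-x}{t-x}:x\in\HH_-\Big\}=\Big\{1+\frac{s-t}{t-x}:x\in\HH_-\Big\}
\]
is a closed disc not containing $0$. It contains the numbers $r_k=(s-x_k)/(t-x_k)$. Let $r=(r_k)_{k\ne j}$. Then $A(r)\ne0$ and $\rho(r)\in D_{s,t}$, while $A(r)=\rho(r)=1$ when $s=t$. It follows that $\eta=(\rho(r)-1)/(s-t)$ is holomorphic on $\HH^2$ and has the form
\[
\eta(s,t)=\frac1{t-\Omega(s,t)},\qquad\Omega(s,t)\in\HH_- .
\]
On the diagonal this holds by continuity. Therefore
\[
Q(s,t)=\frac{r_jA(r)-B(r)}{s-t}=A(r)\Big(\frac1{t-x_j}-\frac1{t-\Omega}\Big).
\]

The map $f(x)=(x+i)/(x-i)$ sends $\HH_-$ onto the closed unit disc, and $|f(x_j)|=1$. The function $f(\Omega)=((t+i)\eta-1)/((t-i)\eta-1)$ is holomorphic on $\HH^2$. So $h=1-f(\Omega)/f(x_j)$ is holomorphic and has nonnegative real part. Since $f(x)-f(x')=2i(x'-x)/((x-i)(x'-i))$, we obtain
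\begin{equation}\label{eq:Qformula}
|Q(s,t)|=\tfrac12\,|A(r)|\,|h(s,t)|\,\theta_t(x_j)\,\theta_t(\Omega),
\qquad\theta_t(x)=\frac{|x-i|}{|x-t|},\quad\theta_t(\infty)=1 .
\end{equation}
In particular $|Q(i,i)|=|h(i,i)|/2$.

By \eqref{eq:H1} in each variable, $h$ vanishes everywhere or nowhere. If $Q$ vanishes on $\HH^2$, then it vanishes identically, being a polynomial in $s$ and symmetric under conjugation. This proves the first claim.

For $s=t=iy$ we have $A(r)=1$, and $\theta_{iy}\ge1/y$ on $\HH_-$. Applying \eqref{eq:H1} to $z\mapsto h(z,z)$ gives $|h(iy,iy)|\ge|h(i,i)|/y$. This proves \eqref{eq:Qlower}.

For $s,t\in U$ we have $\theta_t\le4/3$ on $\HH_-$ and $|h(s,t)|\le(4/3)^2|h(i,i)|$. Also
\[
\EE R(s,t)=A(r)\big(p_jr_j+(1-p_j)\rho(r)\big),
\]
and the last factor is within $|s-t|/\Im t\le2/3$ of $1$. Thus $|A(r)|\le3|\EE R(s,t)|$. As $3(4/3)^4<10$, \eqref{eq:Qupper} follows.
\end{proof}

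Suppose that $Q\not\equiv0$. For $t\in\HH$, the zeros of the polynomial $Q(\cdot,t)$ lie in the closed lower half-plane. Each of them is at least as close to $\bar s$ as to $s\in\HH$. Hence
\begin{equation}\label{eq:delta}
\delta(s,t):=1-\Big|\frac{Q(\bar s,t)}{Q(s,t)}\Big|^2\in[0,1],\qquad s,t\in\HH .
\end{equation}
We set $\delta=0$ if $Q\equiv0$. The next lemma shows that $\delta(i,i)$ measures how far $Q$ is from a function of $s$ times a function of $t$.

\begin{lemma}[Approximate factorization]\label{lem:rank}
Let $\delta_0=\delta(i,i)$. Then $\delta(iy,iy)\ge y^{-2}\delta_0$ for $y\ge1$. There is an absolute constant $C$ such that, for $s,s',t,t'\in U^\pm$,
\begin{equation}\label{eq:minor}
|Q(s,t)Q(s',t')-Q(s,t')Q(s',t)|\le C\,\delta_0\,q^2,
\end{equation}
where $q$ is the largest modulus of these four values of $Q$.
\end{lemma}

\begin{proof}
Assume $Q\not\equiv0$. The quotient in \eqref{eq:delta} is holomorphic in $t$. It has the same modulus as $Q(s,\bar t)/Q(s,t)$, which is holomorphic in $s$. So \eqref{eq:H2} applies to $\delta$ in each variable. This gives the first claim, and also $\delta(s,t)\le4\delta_0$ for
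\[
s=i+\alpha/2,\qquad t=i+\beta/2,\qquad|\alpha|,|\beta|<1 .
\]
If $\delta_0>1/8$, then \eqref{eq:minor} is trivial. Otherwise $\delta\le1/2$ on this bidisc, so neither $Q(s,t)$ nor $Q(\bar s,t)$ vanishes there. Expand
\[
\log Q(s,t)=\sum_{k,l\ge0}F_{kl}\,\alpha^k\beta^l,\qquad
\log Q(\bar s,t)=\sum_{k,l\ge0}G_{kl}\,\bar\alpha^k\beta^l .
\]
Twice the real part of the difference is $-\log(1-\delta)$, which lies in $[0,8\delta_0]$. Take its Fourier coefficients on the tori $|\alpha|=|\beta|=\tau$ and let $\tau\uparrow1$. For $k,l\ge1$, each of
\[
F_{kl},\qquad G_{kl},\qquad F_{k0}-\overline{G_{k0}},\qquad F_{0l}-G_{0l},\qquad2\Re(F_{00}-G_{00})
\]
then has modulus at most $8\delta_0$. Let $2\vartheta=\Im(F_{00}-G_{00})$ and define, on $U$,
\[
\phi(s)=\exp\Big(i\vartheta+\sum_{k\ge1}F_{k0}\alpha^k\Big),\qquad
\psi(t)=\exp\Big(-i\vartheta+\sum_{l\ge0}F_{0l}\beta^l\Big).
\]
On $U$ we have $|\alpha|,|\beta|\le1/2$. Summing geometric series gives
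\[
Q(s,t)=\phi(s)\psi(t)e^{O(\delta_0)},\qquad Q(\bar s,t)=\overline{\phi(s)}\,\psi(t)e^{O(\delta_0)},
\]
with absolute constants. Extend $\phi$ and $\psi$ to $U^\pm$ by $\phi(\bar s)=\overline{\phi(s)}$ and $\psi(\bar t)=\overline{\psi(t)}$. By the symmetry of $Q$, the first formula then holds for all $s,t\in U^\pm$. The two products in \eqref{eq:minor} therefore have ratio $e^{O(\delta_0)}$.
\end{proof}

\section{A variance inequality and its equality case}\label{sec:finite}

We now add up the Palm increments. For $2n$ distinct points $s_1,\dots,s_n,t_1,\dots,t_n$ of $U^\pm$, define
\[
M=\Big[\frac{R(s_k,t_l)}{s_k-t_l}\Big]_{k,l=1}^n .
\]
For a finite configuration, $R(s,t)$ is a function of $s$ divided by a function of $t$. Hence
\begin{equation}\label{eq:cauchy}
\det M=\det\Big[\frac1{s_k-t_l}\Big]\prod_{k=1}^nR(s_k,t_k),
\end{equation}
and the Cauchy determinant on the right is not zero. Let $\mathcal T$ be the finite set of pairs $(s,t)$ such that $s$ or $\bar s$ is one of the $s_k$, and $t$ or $\bar t$ is one of the $t_l$.

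\begin{proposition}[The deficit of a finite model]\label{prop:finite}
For every finite model:
\begin{enumerate}
\item[(a)] $\Psi(y)\ge0$ for all $y>0$;
\item[(b)] $\Psi(1)\le y^6\,\Psi(y)$ for all $y\ge1$;
\item[(c)] $\displaystyle|\EE\det M-\det\EE M|\le C\,\Psi(1)^{1/2}\max_{(s,t)\in\mathcal T}\|R(s,t)\|_{L^{2n}}^n$.
\end{enumerate}
The constant $C$ depends only on the points $s_k,t_l$.
\end{proposition}

\begin{proof}
Let $\Fcal_j$ be generated by $X_1,\dots,X_j$, and put $\varepsilon_j=X_j-\EE(X_j\mid\Fcal_{j-1})$. Given $\Fcal_{j-1}$ we have a finite model. Let $Q_j$ and $\delta_j$ be its functions from Section~\ref{sec:palm} at the index $j$, both set to zero if $X_j$ is already determined. Then
\[
\EE(Y\mid\Fcal_j)-\EE(Y\mid\Fcal_{j-1})=\varepsilon_jQ_j .
\]
Martingale increments are orthogonal, so \eqref{eq:deficit} and \eqref{eq:delta} give
\begin{equation}\label{eq:sum}
\Psi(y)=4y^2\,\EE\sum_{j=1}^N\varepsilon_j^2\,|Q_j(iy,iy)|^2\,\delta_j(iy,iy).
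\end{equation}
This proves (a). For $y\ge1$, \eqref{eq:Qlower} and Lemma~\ref{lem:rank} show that each term is at least $y^2y^{-6}y^{-2}$ times its value at $y=1$. This proves (b).

For (c) we may assume $n\ge2$. Let $M_j=\EE(M\mid\Fcal_j)$, with increments
\[
\Delta_j=M_j-M_{j-1}=\varepsilon_j\,[Q_j(s_k,t_l)]_{k,l},
\]
and let $\|\cdot\|$ denote the largest modulus of an entry. Let $H$ be the maximum of $|\EE(R(s,t)\mid\Fcal_j)|$ over $0\le j\le N$ and $(s,t)\in\mathcal T$. Then $\|M_j\|\le CH$. By \eqref{eq:delta} and conjugation, reflecting the arguments of $Q_j$ into $\HH$ does not decrease its modulus. So \eqref{eq:Qupper} gives
\[
\|\Delta_j\|\le10\,H\,|\varepsilon_jQ_j(i,i)| .
\]

Expand $\det(M_{j-1}+\Delta_j)$ by multilinearity in the rows. The terms with exactly one row of $\Delta_j$ have mean zero given $\Fcal_{j-1}$. In a term with two or more such rows, use the Laplace expansion along two of them, and then \eqref{eq:minor}. The total of these terms is at most
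\[
CH^{n-2}\,\delta_j(i,i)\,\|\Delta_j\|^2
\le CH^{n-1}\,\|\Delta_j\|\;|\varepsilon_jQ_j(i,i)|\,\delta_j(i,i)^{1/2}.
\]
Sum over $j$, take expectations, and apply the Cauchy--Schwarz inequality and \eqref{eq:sum}:
\[
|\EE\det M-\det\EE M|\le C\,\Psi(1)^{1/2}\Big(\EE\Big[H^{2n-2}\sum_j\|\Delta_j\|^2\Big]\Big)^{1/2}.
\]
By the inequalities of Doob and Burkholder, both $H$ and $(\sum_j\|\Delta_j\|^2)^{1/2}$ have $L^{2n}$ norm at most $C\max_{\mathcal T}\|R(s,t)\|_{L^{2n}}$. H\"older's inequality completes the proof.
\end{proof}

Every number of modulus one equals $(x+i)/(x-i)$ for some $x\in\R\cup\{\infty\}$. So the inequality $\Psi(1)\ge0$ has the following form, which does not mention the line.

\begin{corollary}[Products fluctuate less than sums]\label{cor:phases}
Let $X\in\{0,1\}^N$ have deterministic sum and stable generating polynomial, and let $|z_1|=\dots=|z_N|=1$. Then
\[
\Var\Big(\prod_{k:X_k=1}z_k\Big)\le\Var\Big(\sum_{k:X_k=1}z_k\Big).
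\]
\end{corollary}

\section{Identification through a single number}\label{sec:main}

\begin{theorem}[One number identifies the sine process]\label{thm:main}
Let $S$ be a stationary strongly Rayleigh point process on $\R$ with intensity $\lambda>0$.
\begin{enumerate}
\item[(a)] \emph{Sharp bounds.} For every $a>0$, we have $0\le J_a(S)\le J_a^*$.
\item[(b)] \emph{One scale.} Fix any $a>0$. Then $J_a(S)=0$ if and only if $S$ is Poisson, and $J_a(S)=J_a^*$ if and only if $S$ is the sine process.
\item[(c)] \emph{Low frequencies.} If $\sigma(\xi)\le|\xi|+o(|\xi|^7)$ as $\xi\to0$, then $S$ is the sine process.
\item[(d)] \emph{Stability.} For distinct $s_1,\dots,s_n,t_1,\dots,t_n\in U^\pm$ there is $C$, depending only on these points and on $\lambda$, such that
\begin{equation}\label{eq:ratios}
\bigg|\,\EE\prod_{k=1}^nR(s_k,t_k)-\frac{\det\big[e_\lambda(s_k,t_l)/(s_k-t_l)\big]}{\det\big[1/(s_k-t_l)\big]}\bigg|\le C\,\big(J_2^*-J_2(S)\big)^{1/2}.
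\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
The three statements of Proposition~\ref{prop:finite} pass to $S\cap[-L,L]$ by Lemma~\ref{lem:approx}. Together with \eqref{eq:cauchy}, they pass to $S$ by Lemma~\ref{lem:mean}.

(a) The lower bound holds because $g\le1$. The upper bound is $\Psi(a/2)\ge0$, by Lemma~\ref{lem:deficit}.

(d) Combine Proposition~\ref{prop:finite}(c) with \eqref{eq:cauchy}, \eqref{eq:mean} and \eqref{eq:deficit2}.

(b) The Poisson case follows from Proposition~\ref{prop:poisson}, and the sine process attains $J_a^*$ by Lemma~\ref{lem:deficit}. Suppose that $J_a(S)=J_a^*$. Both sides are unchanged if $S$ and $a$ are dilated by the same factor, so we may take $a=2$. Let $S^*$ be the sine process with the intensity of $S$. Part (d) applies to both processes, with right-hand side zero. Hence they give the same value to $\EE\prod_kR(s_k,t_k)$, for every $n$ and all distinct points of $U^\pm$.

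Expanding the product, the same is true of $\EE\prod_kY(s_k,t_k)$. Since $Y$ is continuous in every $L^p$, we may let points coincide. Thus $S$ and $S^*$ have the same moments
\[
\EE\prod_{k=1}^nm(t_k),\qquad t_1,\dots,t_n\in U^\pm .
\]
As $m(\bar t)=\overline{m(t)}$, they give the same mixed moments to the variables
\[
u(t)=-\Im m(t)=\sum_x\frac{\Im t}{|t-x|^2},\qquad t\in U .
\]
These variables have exponential moments, by \eqref{eq:subpoisson} and monotone convergence. So their joint laws agree.

Finally, $u/\pi$ is the Poisson integral of the configuration. It is harmonic on $\HH$, so it is determined by its values on a countable dense subset of $U$, and it determines the configuration. The map from configurations to these values is Borel and injective, and therefore has a Borel inverse on its image. Hence $S$ and $S^*$ have the same law.

(c) Given $\epsilon>0$, choose $\xi_0\in(0,\lambda)$ such that $\sigma(\xi)\le\xi+\epsilon\xi^7$ on $[0,\xi_0]$. By \eqref{eq:deficit2} and $\sigma\le\lambda$,
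\[
\Psi(y)\le7!\,\epsilon\,(4\pi y)^{-6}+4\pi\lambda y\,e^{-4\pi y\xi_0}.
\]
Multiply by $y^6$, and let $y\to\infty$ and then $\epsilon\to0$. Proposition~\ref{prop:finite}(b) gives $\Psi(1)=0$. So $J_2(S)=J_2^*$, and (b) applies.
\end{proof}

Parts (b) and (c) use different information. In (b) the scale is arbitrary and fixed in advance, and all frequencies enter. In (c) nothing is assumed outside an arbitrarily small neighbourhood of frequency zero. The ramp near the origin then forces the rest of the ramp, the plateau, and all higher correlations.

\begin{corollary}[Least fluctuations and least energy]\label{cor:variance}
Let $S$ be as in Theorem~\ref{thm:main}, and let $\gamma_0$ be Euler's constant. For every $L>0$,
\begin{equation}\label{eq:DM}
\Var\,|S\cap[0,L]|\ \ge\ \frac{\log(\pi^2\lambda L)+\gamma_0}{\pi^2}.
\end{equation}
For each $\alpha\in(0,1)$, the sine process is the unique minimizer of the Riesz energy $\int|x|^{-\alpha}(g(x)-1)\,dx$ among these processes with intensity $\lambda$.
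\end{corollary}

\begin{proof}
By dilation take $\lambda=1$, and put $b=\pi L/2$. Since $|x|\arctan(b/|x|)\le\frac\pi2\min(|x|,L)$,
\[
\int_0^bJ_a(S)\,da=\int\Big(b-|x|\arctan\frac b{|x|}\Big)(1-g(x))\,dx\ge\frac\pi2\int(L-|x|)_+(1-g(x))\,dx .
\]
The variance equals $L-\int(L-|x|)_+(1-g(x))\,dx$. By Theorem~\ref{thm:main}(a),
\[
\pi^2\,\Var\,|S\cap[0,L]|\ge2\pi\int_0^b\big(1-J_a(S)\big)\,da\ge\int_0^{\pi^2L}\frac{1-e^{-v}}v\,dv\ge\log(\pi^2L)+\gamma_0 .
\]
For the energy, write $|x|^{-\alpha}=c_\alpha\int_0^\infty a^2(a^2+x^2)^{-1}a^{-1-\alpha}\,da$ with $c_\alpha>0$, and use parts (a) and (b).
\end{proof}

The number variance of the sine process is $\pi^{-2}(\log(2\pi\lambda L)+\gamma_0+1)+o(1)$ \citep{DysonMehta}. For large $L$ it exceeds the bound \eqref{eq:DM} by less than $0.06$.

The theorem has an exact finite counterpart on the unit circle, where the strong Rayleigh property is defined through counts in arcs.

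\begin{corollary}[The circular unitary ensemble]\label{cor:cue}
Let $\{z_1,\dots,z_n\}$ be a rotation-invariant strongly Rayleigh process with exactly $n\ge1$ points on the unit circle. Then $\EE|z_1+\dots+z_n|^2\ge1$. Equality holds if and only if the points are distributed as the eigenvalues of a Haar unitary matrix.
\end{corollary}

\begin{proof}
Identify the circle with $\R\cup\{\infty\}$ by $z=(x+i)/(x-i)$. The proof of Lemma~\ref{lem:approx} applies with arcs, so Proposition~\ref{prop:finite} holds for the process. For $t\in\HH$, the factor $(s-x)/(t-x)$ is holomorphic in $z$ on the closed unit disc. Averaging over rotations gives
\[
\EE R(s,t)=\Big(\frac{s+i}{t+i}\Big)^n .
\]
Since $\sum_k(z_k-1)=-2i\,m(i)$, we get $\Psi(1)=\EE|\sum_kz_k|^2-1$, which proves the inequality. If $\Psi(1)=0$, then Proposition~\ref{prop:finite}(c) determines the expected products of ratios. These determine the law, as in the proof of Theorem~\ref{thm:main}(b). The eigenvalues of a Haar unitary matrix form a Hermitian determinantal process and attain equality.
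\end{proof}

\begin{remark}[Palm domination does not suffice]
The Poisson end of \eqref{eq:intro} needs only the domination $S^0\preceq S\cup\{0\}$ of the Palm version $S^0$ \citep{FFGM}. The sine end needs more. Let $S=\{k+V+V_k:k\in\Z\}$, with $V$ and the $V_k$ independent and uniform on $[0,1]$. Its Palm version is obtained by moving to the origin the point of the cell $[k+V,k+V+1)$ that contains the origin, so the domination holds. But $1-g(x)=(1-|x|)_+$, and hence $J_a(S)\ge1-1/(6a^2)>J_a^*$ for $a\ge2$. This process is a mixture of nonstationary strongly Rayleigh processes, so the theorem does not extend to such mixtures either.
\end{remark}

\begin{remark}[Scope of the hypotheses]
The error in (c) cannot be relaxed to $O(\xi^2)$. Displacing the points of the sine process by independent Gaussian variables of law $\nu$ gives a stationary strongly Rayleigh process with
\[
\sigma(\xi)=\lambda-|\widehat\nu(\xi)|^2(\lambda-|\xi|)_+=|\xi|+O(\xi^2).
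\]
We do not know whether $o(\xi^2)$ suffices. In $\R^d$, $d\ge2$, the theorem applies to every smoothed Gaussian projection of a stationary strongly Rayleigh process, but it does not single out a most repulsive process there.
\end{remark}

\section{The test}\label{sec:test}

We observe on $[0,L]$ a stationary strongly Rayleigh process $S$ of intensity one, and test $H_0$: $S$ is the sine process. Fix $a>0$ and let
\[
T_L=\frac1L\sum_{\substack{x,x'\in S\cap[0,L]\\x\ne x'}}\frac{a^2}{a^2+(x-x')^2}.
\]
For a level $\alpha\in(0,1)$, reject $H_0$ when $T_L$ exceeds its $(1-\alpha)$-quantile under the sine process. Although $T_L$ sees only pairs, no alternative in the class escapes it.

\begin{proposition}[Consistency]
If $S$ is not the sine process, the probability of rejection tends to one as $L\to\infty$.
\end{proposition}

\begin{proof}
We first show that $S$ is mixing, by an argument of \citet{Newman}. Let $Z=S(\varphi)$ and $Z'=S(\varphi')$, for nonnegative step functions with disjoint compact supports. The functions $v\pm e^{-v}$ are nondecreasing on $[0,\infty)$. Negative association, with the four choices of signs, gives
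\[
|\Cov(e^{-Z},e^{-Z'})|\le-\Cov(Z,Z').
\]
The right side tends to zero when $\varphi'$ is translated to infinity, because $1-g$ is integrable. This is the Laplace functional criterion for mixing \citep[\S12.3]{DVJ}.

Apply the ergodic theorem to the pairs at distance at most $b$. The remaining pairs contribute at most $\int_{|x|>b}a^2(a^2+x^2)^{-1}dx$ to $\EE T_L$. Letting $b\to\infty$, we get $T_L\to\pi a-J_a(S)$ in probability. In particular the null quantile tends to $\pi a-J_a^*$, which is strictly smaller by Theorem~\ref{thm:main}.
\end{proof}

\section{Application: zeros of the Riemann zeta function}\label{sec:zeta}

Assume the Riemann Hypothesis, and write the nontrivial zeros as $\frac12+i\gamma$. Let $w$ be a Schwartz probability density with compactly supported Fourier transform. Draw a height $\tau$ with density $T^{-1}w((\tau-T)/T)$, and form the point process
\[
Z_T=\Big\{\frac{\log T}{2\pi}\,(\gamma-\tau)\Big\}_\gamma .
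\]
With this smooth choice of height, the \emph{GUE hypothesis} says that $Z_T$ converges in law to the sine process of intensity one. We use Montgomery's theorem in the form given by \citet[Theorem~1.1]{HughesRudnick}: if $\varphi$ is real and even and $\widehat\varphi\in C_c^\infty(-1,1)$, then, as $T\to\infty$,
\begin{equation}\label{eq:montgomery}
\EE Z_T(\varphi)\to\int\varphi,\qquad\Var Z_T(\varphi)\to\int|\xi|\,\widehat\varphi(\xi)^2\,d\xi .
\end{equation}

\begin{corollary}[The GUE hypothesis as negative dependence]\label{cor:zeta}
Assume the Riemann Hypothesis. The family $(Z_T)_{T\ge2}$ is tight, and each of its strongly Rayleigh limit points as $T\to\infty$ is the sine process. Hence the GUE hypothesis holds if and only if all the limit points are strongly Rayleigh.
\end{corollary}

\begin{proof}
There are $O(\log(2+|v|))$ ordinates in $[v,v+1]$. Therefore
\[
\EE|Z_T\cap[k,k+1]|\le C\log(2+|k|),
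\]
uniformly in $T\ge2$. This gives tightness. It also shows that, if $Z_T\to S$ along a subsequence, then $Z_T(\varphi)\to S(\varphi)$ in law for Schwartz functions $\varphi$.

Translating $Z_T$ by a fixed amount changes the law of $\tau$ by $o(1)$ in total variation, so $S$ is stationary. For $\varphi$ as in \eqref{eq:montgomery} the second moments are bounded, so the means converge and $S$ has intensity one. By Fatou's lemma, $\Var S(\varphi)\le\int|\xi|\widehat\varphi(\xi)^2d\xi$.

If $S$ is strongly Rayleigh, its spectral density is even and continuous. Then \eqref{eq:spectral} gives $\sigma(\xi)\le|\xi|$ on $(-1,1)$, and Theorem~\ref{thm:main}(c) applies. Conversely, the sine process is strongly Rayleigh.
\end{proof}

The proof would work equally well if \eqref{eq:montgomery} were known only for Fourier support in an arbitrarily small interval around the origin.

\appendix
\section{Some proofs}\label{app:proofs}

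\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Partition $I$ into intervals of length at most $1/n$. On a countable space, convergence in law is convergence in total variation. So there is a bounded vector $Z$, with stable generating polynomial $G$, within total variation distance $1/n$ of the vector of counts. Let $S_n$ have $Z_k$ points at the left endpoint of the $k$th interval. Then $S_n\to S\cap I$ in law.

We realize $S_n$ by a finite model. Let $\nu$ be the total degree of $G$. The homogenization $z_0^\nu G(z/z_0)$ of a stable polynomial with nonnegative coefficients is stable \citep[Theorem~4.5]{BBL}. Attach the new variable to the site $\infty$. Next replace each power $z_k^l$ by $\binom\nu l^{-1}$ times the $l$th elementary symmetric polynomial in $\nu$ new variables, all attached to the same site. This polarization preserves stability, by the Grace--Walsh--Szeg\H{o} theorem \citep[Corollary~4.7]{BBL}. The result is the required finite model.

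The polynomial $G(z,\dots,z)$ has only real zeros, so $|S_n|$ is distributed as a sum of independent Bernoulli variables. Hence
\[
\Var|S_n|\le\EE|S_n|,\qquad\EE c^{|S_n|}\le e^{(c-1)\EE|S_n|}\quad(c\ge1).
\]
The first bound, Chebyshev's inequality and the tightness of $|S_n|$ show that the means are bounded. The second then makes $F(S_n)$ uniformly integrable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poisson}]
Let $P$ be the generating polynomial of one of the finite models $S_n$ of Lemma~\ref{lem:approx}, and regard $v$ as a vector indexed by the sites, with $v(\infty)=0$. The polynomial $z\mapsto P(z\1-v)$ is monic. Its zeros $\mu_k$ are real by stability. They lie between $\min v$ and $\max v$, because $P$ is homogeneous with nonnegative coefficients. By homogeneity,
\[
\EE\prod_{x\in S_n}(1+\tau v(x))=\prod_k(1+\tau\mu_k).
\]
Comparing the coefficients of $\tau$ and $\tau^2$ gives
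\[
\sum_k\mu_k=\EE S_n(v),\qquad\sum_k\mu_k^2=\EE S_n(v^2)-\Var S_n(v).
\]
Since $0\le1+\mu_k\le e^{\mu_k}$, both inequalities in \eqref{eq:subpoisson} follow as $n\to\infty$.

Two half-open dyadic intervals of the same length are disjoint or equal. Negative association in the first case, and the variance bound in the second, show that the second factorial moment measure of their product is at most $\lambda^2$ times its area. So this measure has a density $\lambda^2g(x-x')$ with $0\le g\le1$, and $S$ is simple. Dividing $\Var|S\cap[0,L]|\ge0$ by $L$ and letting $L\to\infty$ gives $\lambda\int(1-g)\le1$.

If $g=1$, then $\sum_k\mu_k^2\to0$. We have $1+\mu\ge e^{\mu-\mu^2}$ for $|\mu|\le1/2$, so the first inequality in \eqref{eq:subpoisson} is an equality when $|v|\le1/2$. Replacing $v$ by $\tau v$ and using analyticity in $\tau$ removes this restriction. Thus $S$ has the generating functional of a Poisson process.
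\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mean}]
Use the subscript $L$ for $S\cap[-L,L]$, and put $d=s-t$. By \eqref{eq:subpoisson},
\[
\EE|R_L(s,t)|^p\le\exp\Big(\lambda\int_{-L}^L\Big(\Big|1+\frac d{t-x}\Big|^p-1\Big)dx\Big).
\]
The integrand is $-p\Re(d)/x+O(x^{-2})$ at infinity, and the odd term cancels. So the right side is bounded uniformly in $L$ and locally uniformly in $(s,t)$.

By \eqref{eq:spectral} and $\sigma\le\lambda$, the centred variables $m_L(t)-\EE m_L(t)$ converge in $L^2$. Also $\EE m_L(t)\to-i\pi\lambda\operatorname{sgn}(\Im t)$. Write
\[
R_L(s,t)=e^{d\,m_L(t)}\prod_{x\in S,\,|x|\le L}\Big(1+\frac d{t-x}\Big)e^{-d/(t-x)} .
\]
The product converges almost surely, because $\EE\sum_x|t-x|^{-2}=\pi\lambda/|\Im t|$. Hence $R_L$ converges in probability, and so in every $L^p$. The $R_L$ are locally bounded holomorphic functions with values in $L^p$. By Vitali's theorem they converge locally uniformly, together with their derivatives. This covers $Y_L(s,t)=\int_0^1\partial_sR_L(t+\tau d,t)\,d\tau$ and $m_L$.

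It remains to prove \eqref{eq:mean}, and by conjugation we may take $t\in\HH$. Shifting the window $[-L,L]$ by a fixed amount adds or removes a tight number of factors, each equal to $1+O(1/L)$. So the limit does not change. By stationarity, the holomorphic function $t\mapsto\EE R(t+d,t)$ is invariant under real translations, and is therefore constant on $\HH$.

Now let $t=iy$ and $y\to\infty$. Both $\Var\,m(iy)$ and $\EE\sum_x|iy-x|^{-2}$ are at most $\pi\lambda/y$. The last display then shows that $R(iy+d,iy)\to e^{-i\pi\lambda d}$ in probability. The first display, with $p=2$, bounds its second moment by $\exp(2\pi\lambda|d|+\pi\lambda|d|^2/y)$. The means therefore converge, and the constant is $e^{-i\pi\lambda d}$.
\end{proof}

\end{document}
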